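# Universality and the topological expansion in the convergent two-matrix model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Hermitian two-matrix model as a convergent integral, for general real polynomial potentials. We prove that the eigenvalues of each matrix have sine-kernel statistics at every point where the limiting density is positive, and Airy statistics at regular edges. We show that the spectral curve is a maximal real curve whose genus is at most the number of spectral gaps. In the one-cut regular case, which includes every convex action, we prove that the Chekhov–Eynard–Orantin recursion gives the true asymptotic expansion to all orders.

## 1. Introduction

Let $V,W$ be real polynomials of even degrees $d_1+1,\ d_2+1\ge4$ with positive leading coefficients. The two-matrix model is the probability measure

$$Z_N^{-1}e^{-N\operatorname{Tr}(V(A)+W(B)-AB)}\,dA\,dB$$

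on pairs of $N\times N$ Hermitian matrices. Any nonzero coupling constant can be scaled to $1$.

Chekhov, Eynard and Orantin [CEO] solved the *formal* version of this model by what is now called topological recursion. They left the convergent integral as an open problem. Its asymptotic analysis is also on Deift's list of open problems [D].

### Previous results

Guionnet [G, Theorem 1.1] proved that the empirical spectral measures of $A$ and $B$ converge almost surely to deterministic, compactly supported probability measures $\mu$ and $\tilde\mu$. Eynard and Mehta [EM] showed that the eigenvalues of $A$ form a determinantal process. Its kernel $K_N$ is recalled in §2. To my knowledge, the best finer results are the following.

- **Universality** is known when $V$ is even and $W$ is an even quartic, by Riemann–Hilbert analysis (Duits–Kuijlaars [DK], Mo [Mo], Duits–Kuijlaars–Mo [DKM]). It is also known for small coupling (Figalli–Guionnet [FG]).
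- **The real structure of the spectral curve** is known in the same even quartic case [DKM]. For the related external source model see [MFS].
- **Expansions to all orders** are known for small perturbations of Gaussian models [MS, PS]. Jekel, Nikitopoulos and Parraud [JNP] reach order $k$ when the Hessian is within $O(1/k)$ of the identity.

### Results

Put

$$Y(x)=V'(x)-\int\frac{d\mu(t)}{x-t},\qquad X(y)=W'(y)-\int\frac{d\tilde\mu(t)}{y-t}.$$

For real $x$, $Y(x)$ denotes the boundary value from the upper half-plane $\mathbb C^+$. Each statement about $A$ has a symmetric counterpart for $B$.

**Theorem 1 (bulk universality).** *For all $V,W$, the measure $\mu$ has a continuous density $\rho$. Uniformly for $x,\zeta,\zeta'$ in compact subsets of $\mathbb R$,*

$$\frac{e^{(\zeta-\zeta')\operatorname{Re}Y(x)}}{N}\,K_N\Big(x+\frac\zeta N,\;x+\frac{\zeta'}N\Big)\longrightarrow\frac{\sin\big(\pi\rho(x)(\zeta-\zeta')\big)}{\pi(\zeta-\zeta')}.$$

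The exponential factor cancels in all correlation functions. No symmetry, convexity, smallness or genericity is assumed, and no point is excluded.

**Theorem 2 (spectral curve).** *For all $V,W$, the points $(x,Y(x))$ and $(X(y),y)$ lie on one irreducible real algebraic curve $E(x,y)=0$, where $E$ is monic of degree $d_2+1$ in $y$. The supports of $\mu$ and $\tilde\mu$ consist of finitely many intervals, say $k$ and $\tilde k$. The compact Riemann surface $\Sigma$ of the curve has genus at most $k+\tilde k-2$. It is an M-curve: the number of its real ovals is its genus plus one.*

The formal model, by contrast, allows any genus up to $d_1d_2-1$.

**Theorem 3 (edge universality).** *Let $b$ be the right endpoint of an interval of the support, with $\rho(x)\sim\pi^{-1}c^{3/2}\sqrt{b-x}$ and $c>0$. Suppose that $Y(b)$ is only a double root of $E(b,\cdot)$. Then there are $b_N\to b$ such that, after conjugating the kernel,*

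$$\frac1{cN^{2/3}}K_N\Big(b_N+\frac{\zeta}{cN^{2/3}},\;b_N+\frac{\zeta'}{cN^{2/3}}\Big)\longrightarrow\frac{\operatorname{Ai}(\zeta)\operatorname{Ai}'(\zeta')-\operatorname{Ai}'(\zeta)\operatorname{Ai}(\zeta')}{\zeta-\zeta'}$$

*locally uniformly on $\mathbb R^2$.*

We shall also use matrices of size $n\ne N$, keeping the factor $N$ in the exponent. A sequence of models is **admissible** if $N\to\infty$, $n/N\to1$, and its potentials have the same degrees as $V,W$ and converge to them. Consider the following analogues of the usual one-matrix hypotheses.

**(H1)** Each of the densities $\rho,\tilde\rho$ is positive exactly on an open interval and vanishes like a square root at its ends.

**(H2)** Either the curve $E=0$ has no singular point in $\mathbb R^2$, or there are no outliers. The latter means that along every admissible sequence, for both matrices, the expected number of eigenvalues outside any neighbourhood of the limiting support tends to $0$.

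**Theorem 4 (topological expansion).** *Under (H1) and (H2), the curve has a parametrization*

$$x(z)=z+\sum_{k=0}^{d_2}\alpha_kz^{-k},\qquad y(z)=\frac\gamma z+\sum_{k=0}^{d_1}\beta_kz^k. \tag{1.1}$$

*The joint cumulants have the full asymptotic expansions*

$$\kappa(\operatorname{Tr}A^{k_1},\dots,\operatorname{Tr}A^{k_m})\sim(-1)^m\sum_{g\ge0}N^{2-2g-m}\operatorname*{Res}_{z_1,\dots,z_m=\infty}\omega_{g,m}\prod_ix(z_i)^{k_i}. \tag{1.2}$$

Here $\omega_{0,1}=-y\,dx$ and $\omega_{0,2}=dz_1dz_2/(z_1-z_2)^2$. The other terms are given by the recursion of [CEO]:

$$\omega_{g,m+1}(z_0,z_I)=\sum_{x'(a)=0}\operatorname*{Res}_{z=a}\frac{\frac12\int_{\sigma z}^{z}\omega_{0,2}(z_0,\cdot)}{\omega_{0,1}(z)-\omega_{0,1}(\sigma z)}\Big[\omega_{g-1,m+2}(z,\sigma z,z_I)+{\sum}'\omega_{g_1,1+|I_1|}(z,z_{I_1})\,\omega_{g_2,1+|I_2|}(\sigma z,z_{I_2})\Big].$$

The map $\sigma$ is the local involution preserving $x$. The primed sum runs over $g_1+g_2=g$ and $I_1\sqcup I_2=I$, omitting terms containing $\omega_{0,1}$. If $x'$ has multiple zeros, the coefficients in (1.2) are defined by continuity; the proof shows that this is possible.

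**Theorem 5 (convex actions).** *If $V(x)+W(y)-xy$ is convex on $\mathbb R^2$, then (H1) and (H2) hold. Moreover*

$$\log(Z_N/Z_N^0)\sim\sum_{g\ge0}N^{2-2g}F_g .$$

*Here $Z_N^0$ corresponds to $V_0=2x^2$, $W_0=2y^2$. The coefficient $F_g$ is the genus $g$ term of the formal series $\log(Z/Z^0)$ studied in [CEO], continued analytically along the segment from $(V_0,W_0)$ to $(V,W)$.*

We do not treat expansions to all orders when there are several cuts.

### Method

Total positivity of $e^{xy}$ bounds logarithmic derivatives of ratios of biorthogonal functions. Solutions of the differential system of Bertola, Eynard and Harnad [BEH] are therefore approximate eigenvectors of its coefficient matrix, down to distance $1/N$ from the real axis. This replaces steepest descent.

We use the results of [G] and [EM] stated above, and we use [CEO] only to identify coefficients. Real zeros and interlacing for the biorthogonal polynomials are due to [EMc] and [DGK], and are reproved below. The use of band matrices for moments follows [H, BD]. Other precedents are the use of Herglotz functions for universality [ELS], the link between positivity and M-curves [DN, KOS], and the use of string equations for one-matrix expansions [APS].

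## 2. Estimates at finite $N$

Write $\hbar=1/N$ and $d=d_2$. Let $\mathbb E_n$ be the expectation for matrices of size $n$. A tilde denotes the object obtained by exchanging $(A,V)$ and $(B,W)$.

### 2.1 Standard identities

Let $\langle f,g\rangle=\iint f(x)g(y)e^{-N(V(x)+W(y)-xy)}dx\,dy$. For increasing $x_i$ and $y_j$ we have $\det(e^{Nx_iy_j})>0$. By Andréief's identity the moment determinants are positive. So there are monic polynomials with $\langle p_n,q_m\rangle=h_n\delta_{nm}$ and $h_n>0$. Put $\gamma_n=h_n/h_{n-1}$ and

$$\psi_n=p_ne^{-NV},\qquad \phi_n(x)=\frac1{h_n}\int q_n(y)e^{-N(W(y)-xy)}dy,$$

$$C_n(w)=\int\frac{\phi_n(x)e^{-NV(x)}}{w-x}dx,\qquad\chi_n=e^{NV}C_n\qquad(w\in\mathbb C^+).$$

Then $p_n(x)=\mathbb E_n\det(x-A)$, and the correlation kernel is $K_n(x,x')=\sum_{k<n}\psi_k(x)\phi_k(x')$.

Define $Q_{nm}=\langle xp_n,q_m\rangle/h_m$ and $P_{nm}=\langle p_n,yq_m\rangle/h_m$. Regard $\psi$ as a column and $\phi,\chi$ as rows. Integration by parts gives (see [BEH])

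$$Q\psi=x\psi,\quad P\psi=-\hbar\psi',\quad\phi Q=x\phi,\quad\phi P=\hbar\phi',\quad[P,Q]=\hbar .$$

By orthogonality, $(\chi Q)_m=w\chi_m-\delta_{m0}e^{NV}$, and $(\chi P)_m=\hbar\chi_m'$ for $m\ge d_1$.

The matrix $Q$ is supported on $-d\le m-n\le1$, with $Q_{n,n+1}=1$. The entry $Q_{n,n-d}$ is $h_n/h_{n-d}$ times the leading coefficient of $W'$. The matrix $P$ is supported on $-1\le m-n\le d_1$, with $P_{n,n-1}=\gamma_n$. With $h=\operatorname{diag}(h_n)$ we have $\tilde Q=hP^Th^{-1}$ and $\tilde P=hQ^Th^{-1}$.

Differentiating $p_n$ and $q_m$ gives the **string equations**

$$(V'(Q)-P)_{nm}=n\hbar\,\delta_{m,n-1}\quad(m\ge n-1),\qquad(W'(P)-Q)_{nm}=0\quad(m\le n). \tag{2.1}$$

Now replace $V$ by $V-\hbar sx$. The matrix of $\partial_s$ acting on $\psi$ is upper triangular by biorthogonality, and it differs from $Q$ by a strictly lower triangular matrix. It therefore equals $Q_+$, the upper part of $Q$ including the diagonal. This gives the **Toda equations**, where $n\ge1$:

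$$\dot\psi_n=\psi_{n+1}+Q_{nn}\psi_n,\quad\dot\chi_n=-\chi_{n-1}-Q_{nn}\chi_n,\quad\dot Q=[Q_+,Q],\quad\dot P=[Q_+,P]. \tag{2.2}$$

### 2.2 Consequences of total positivity

By the Schwarz–Pick lemma, a holomorphic function on $\mathbb C^+$ with values in a half-plane bounded by a line through $0$ satisfies

$$|f'/f|\le1/\operatorname{Im}z. \tag{2.3}$$

Define $\pi_n(z,w)=1+(z-w)\sum_{k<n}p_k(z)C_k(w)$.

**Lemma 2.1.** *For $n\ge1$ and $z,w\in\mathbb C^+$, the numbers $p_n(z)$, $C_n(z)$ and $\pi_n(z,w)$ are nonzero. With an absolute constant $C$:*

*(a) $p_n/p_{n-1}$ and $C_{n-1}/C_n$ map $\mathbb C^+$ to itself;*

*(b) $|\partial_z\log(\pi_n(z,w)/p_n(z))|\le C/\operatorname{Im}z$;*

*(c) $|\psi_n(z)\chi_n(z)|\le C/\operatorname{Im}z$.*

*Proof.* Andréief's identity gives $\det(\phi_j(x_i))_{i,j=0}^m>0$ for $x_0<\dots<x_m$. So a nonzero real combination of $\phi_0,\dots,\phi_m$ has at most $m$ real zeros, and some combination changes sign exactly at any $m$ given points. Consequently:

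$(*)$ A nonzero real rational function without real poles that is orthogonal to $\phi_ke^{-NV}$ for all $k<n$ changes sign at least $n$ times.

(a) By $(*)$, nonzero real combinations of $p_{n-1},p_n$ have only real zeros.

Suppose a nonzero real combination of $C_{n-1},C_n$ vanishes at $z$. Let $\phi$ be the same combination of $\phi_{n-1},\phi_n$. By partial fractions, $\phi e^{-NV}/|x-z|^2$ is orthogonal to all polynomials of degree at most $n$. This is impossible, because $\phi$ has at most $n$ sign changes.

So both ratios are finite and nonreal on $\mathbb C^+$. Both are asymptotic to $z$ at $i\infty$, which fixes the sign.

(b) Fix $w$ and put

$$S(z)=(z-\bar w)\pi_n(z,w),\qquad S^*(z)=\overline{S(\bar z)},\qquad T(z)=(z-w)(z-\bar w)p_n(z).$$

The function $\pi_n(x,w)/(x-w)$ is orthogonal to $\phi_ke^{-NV}$ for $k<n$. For $c\in\mathbb C\setminus\{0\}$ and $t\in\mathbb R$, the real polynomial $cS+\bar cS^*+tT$ is nonzero at $w$. Applying $(*)$ to its quotient by $|x-w|^2$ shows that it has at least $n$ real zeros. Its degree is at most $n+2$, and at most $n+1$ if $t=0$. So it has at most one zero in $\mathbb C^+$, and none if $t=0$.

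The case $t=0$ gives $|S^*|\ne|S|$ on $\mathbb C^+$. Since $S^*(w)=0$, we get $|S^*|<|S|$ there. In particular $\pi_n\neq0$. The function

$$H=\frac{T}{S+S^*}=\frac{(z-w)\,p_n}{\pi_n\,(1+S^*/S)}$$

is holomorphic on $\mathbb C^+$, vanishes only at $w$, and takes each real value at most once.

On any disc in $\mathbb C^+\setminus\{w\}$, the image of $\log H$ therefore contains no disc of radius greater than $2\pi$. Bloch's theorem gives $|H'/H|\le C/\min(\operatorname{Im}z,|z-w|)$. Thus the holomorphic function $H'/H-1/(z-w)$ is $O(1/\operatorname{Im}z)$ outside the disc $|z-w|<\frac12\operatorname{Im}w$. By the maximum principle the same holds inside. Applying (2.3) to $1+S^*/S$ proves (b).

(c) At $z=w$ we have $\partial_z\log\pi_n=\sum_{k<n}p_k(w)C_k(w)$. Subtract the estimates (b) for $n$ and $n+1$, and apply (2.3) to $p_{n+1}/p_n$. ∎

In particular, $p_{n-1}/p_n$ and $C_n/C_{n-1}$ are Stieltjes transforms of probability measures.

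**Lemma 2.2.** *Let the coefficients of $V,W$ range over a bounded set, with $V(t),W(t)\ge2t^2-C$. For large $N$ and indices up to $3N$, the zeros of $p_n$ and the entries of $Q,P$ are uniformly bounded. Also $\gamma_n\ge c>0$ for $N/2\le n\le2N$.*

*Proof.* Let $n\le4N$. Condition on $B$, on the eigenvectors of $A$, and on all its unordered eigenvalues but one. The remaining eigenvalue has density proportional to $F(a)^2e^{-N(V(a)-ab)}$, where $F$ is a polynomial of degree $n-1$ and $|b|\le\|B\|$.

Expansion in Legendre polynomials gives $F(a)^2\le C^n(1+|a|)^{2n}\int_{-1}^1F^2$. For $|a|\ge\|B\|$ the conditional density is therefore at most $e^{-N(V(a)-a^2-C(1+|a|))}$. A union bound, together with the symmetric estimate, yields

$$\mathbb P_n\big(\max(\|A\|,\|B\|)\ge t\big)\le e^{-Nt^2/4}\qquad(t\ge t_0).$$

For real $x$ with $|x|$ larger than a constant, it follows that

$$x^{-n}p_n(x)=\mathbb E_n\det(1-A/x)\ge2^{-n-1}-\mathbb E_n\big[\|A\|^n;\ \|A\|>|x|\big]>0 .$$

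So the zeros are bounded.

For fixed $k\ge-1$, the Laurent coefficients of $z^kp_{n-k}/p_n=1+O(1/z)$ are then uniformly bounded, because each ratio $p_{m-1}/p_m$ is the Stieltjes transform of a probability measure on a fixed interval. Comparing coefficients in $z=\sum_kQ_{n,n-k}\,p_{n-k}/p_n$ bounds $Q$. Then (2.1) bounds $P$. By symmetry $\tilde P$ is bounded too.

Finally,

$$n\hbar=\sum_{i<n}[P,Q]_{ii}=\sum_{i<n\le j}P_{ij}Q_{ji}-\gamma_n .$$

The last sum has boundedly many nonzero terms. In each of them $Q_{ji}=\tilde P_{ij}\gamma_{i+1}\cdots\gamma_j=O(\gamma_n)$. Hence $n\hbar\le C\gamma_n$. ∎

### 2.3 The differential system

Let $n/N$ be near $1$, and let $\Pi$ be the projection on indices below $n$. By Lemma 2.2, the recurrence $Qf=zf$ can be solved in both directions near index $n$ with bounded coefficients. Hence $u=(\psi_{n-d},\dots,\psi_n)^T$ satisfies $-\hbar u'=D_Nu$. Here $D_N(z)$ is a real polynomial matrix with bounded degree and bounded coefficients.

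The matrix $[\Pi,Q]$ is supported in rows $n-1,\dots,n+d-1$ and columns $n-d,\dots,n$. After reordering, this block is triangular with diagonal entries $1$ and $-Q_{i,i-d}$, so it has a bounded inverse. Let $v$ be the row $\chi[\Pi,Q]$ restricted to these columns. The recurrences give

$$R(z,w):=v(w)u(z)=e^{N(V(w)-V(z))}\pi_n(z,w),\qquad R(z,z)=1. \tag{2.4}$$

We have $[P,[\Pi,Q]]=[[P,\Pi],Q]$, and $[P,\Pi]$ has finitely many nonzero entries. So $\chi(w)P[\Pi,Q]f=\chi(w)[\Pi,Q]Pf$ for every local solution of $Qf=wf$. Thus

$$-\hbar u'=D_Nu,\qquad\hbar v'=vD_N. \tag{2.5}$$

In particular $v$ extends to an entire function. Since $\operatorname{Im}\chi_m=-\pi\phi_m$ on $\mathbb R$,

$$(x-x')K_n(x,x')=\phi(x')[\Pi,Q]\psi(x)=-\pi^{-1}\operatorname{Im}R(x,x'). \tag{2.6}$$

## 3. The spectral curve

Put $\ell=-\hbar\psi_n'/\psi_n$ and $\ell^*=\hbar\chi_n'/\chi_n$.

**Lemma 3.1.** *Along every admissible sequence, $\ell$ and $\ell^*$ converge to $Y$ locally uniformly on $\mathbb C^+$.*

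*Proof.* We have $\mathbb E_n\operatorname{Tr}A^k=\operatorname{Tr}\Pi Q^k$ and $\operatorname{Var}\operatorname{Tr}A^k=\operatorname{Tr}\Pi Q^k(1-\Pi)Q^k=O(1)$, and likewise for $B$. The derivatives of $\hbar\,\mathbb E_n\operatorname{Tr}A^k$ in the coefficients of $V,W$ are, up to sign, covariances of such traces. So they are bounded. Changing $n$ by one changes this moment by $O(\hbar)$.

By [G], these moments therefore converge to those of $\mu$ along every admissible sequence. The zeros of $p_n$ are the eigenvalues of the $n\times n$ corner of $Q$, and $\operatorname{Tr}(\Pi Q\Pi)^k=\operatorname{Tr}\Pi Q^k+O(1)$. Thus $\ell\to Y$.

By the recurrences, the ratios in Lemma 2.1(a) equal $z+O(1)$ for $\operatorname{Im}z\ge1$. Being self-maps of $\mathbb C^+$, they are locally bounded away from $0$ and $\infty$. By (2.4),

$$\frac1{\psi_n\chi_{n-1}}=1-\sum_{m<n\le i}Q_{im}\frac{\chi_i}{\chi_{n-1}}\frac{\psi_m}{\psi_n}. \tag{3.1}$$

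This function is zero-free, locally bounded, and equal to $1+O((\operatorname{Im}z)^{-2})$ for $\operatorname{Im}z\ge1$. By the theorems of Montel and Hurwitz, its logarithmic derivative is locally bounded. So $\ell^*-\ell=O(\hbar)$ locally. ∎

A **limit pair** is an entrywise limit of $(Q_{n+i,n+j},P_{n+i,n+j})_{i,j\in\mathbb Z}$ along an admissible sequence. It is a pair of commuting band matrices, again written $(Q,P)$.

The set $\mathcal X$ of limit pairs is compact in the product topology and invariant under shifts. Apply Arzelà–Ascoli to the models with potentials $V_N-\hbar sx$. This shows that the Toda equations for $Q,P$ have a solution in $\mathcal X$ through every point. Gronwall's inequality in the supremum norm shows that it is unique. By compactness and uniqueness, the shift and the Toda flow define a continuous action of $\mathbb Z\times\mathbb R$ on $\mathcal X$.

For a limit pair, $D(x)=\lim D_N(x)$ is the matrix of $P$ acting on the solutions of $Qf=xf$. Set $E(x,y)=\det(y-D(x))$. By Lemma 3.1 and its symmetric version, the subsequential limits

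$$f_j=\lim\frac{p_{n+j}(x)}{p_n(x)}\qquad\text{and}\qquad f_j=\lim\frac{h_{n+j}\tilde C_{n+j}(y)}{h_n\tilde C_n(y)} \tag{3.2}$$

are joint eigenvectors of $(Q,P)$. Their eigenvalues are $(x,Y(x))$ and $(X(y),y)$ respectively. By complex conjugation this holds in both half-planes.

For large $x$, the equation $X(y)=x$ has $d$ distinct solutions of order $|x|^{1/d}$, whereas $Y(x)$ has order $|x|^{d_1}$. These are all $d+1$ roots of $E(x,\cdot)$. Hence $E$ does not depend on the limit pair. Monodromy at infinity permutes the $d$ smaller roots cyclically, and $Y$ is not a polynomial. So $E$ is irreducible.

Since $E$ is monic in $y$, the algebraic function $Y$ is continuous up to $\mathbb R$. Therefore $\rho=\pi^{-1}\operatorname{Im}Y$ is continuous and semialgebraic. Its support is a finite union of intervals, and it has finitely many zeros there.

The functions $x,y$ have just two poles on $\Sigma$. At the first, $\infty_x$, the function $1/x$ is a local coordinate. At the second, $\infty_y$, the function $1/y$ is one. The two **physical sheets** are the lifts to $\Sigma$ of the graphs of $Y$ and $X$ over the complements of the supports.

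## 4. Proof of Theorem 1

Let $x_N\to x_0$ be real, and put $Y_0=Y(x_0)$.

**Lemma 4.1.** *Along any admissible sequence, for each $\varepsilon>0$ there are $\delta,L>0$ such that for large $N$*

$$|\ell-Y_0|+|\ell^*-Y_0|\le\varepsilon\quad\text{on}\quad\mathcal R=\{|z-x_0|\le\delta,\ \operatorname{Im}z\ge L\hbar\}.$$

*Proof.* By (2.3), changing $n$ by a bounded amount changes $\ell$ and $\ell^*$ by $O(\hbar/\operatorname{Im}z)$. So (2.5) gives

$$|(D_N-\ell)u|\le\frac{C\hbar}{\operatorname{Im}z}|u|,\qquad|v(D_N-\ell^*)|\le\frac{C\hbar}{\operatorname{Im}z}|v|. \tag{4.1}$$

Therefore $|E(x_0,\ell(z))|\le C(\delta+1/L)+o(1)$ on $\mathcal R$. For small $\delta$ and large $L$, the set $\ell(\mathcal R)$ lies in small disjoint discs around the distinct roots of $E(x_0,\cdot)$. This set is connected. By Lemma 3.1 at $x_0+i\delta$, it meets the disc around $Y_0$. The same argument applies to $\ell^*$. ∎

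**Lemma 4.2.** $\hbar\,|u(x_N)|\,|v(x_N)|\to0$.

*Proof.* Suppose this quantity stays above some $c>0$ along a subsequence. Introduce the Toda time $s$. The linear equations (2.2) and (2.5) have bounded coefficients in the variables $s$ and $\zeta=(z-x_N)/\hbar$. So along a further subsequence there are locally uniform limits

$$f_j(\zeta,s)=\lim\frac{\psi_{n+j}(x_N+\hbar\zeta;s)}{|u(x_N)|},\qquad g_j(\zeta,s)=\lim\frac{\chi_{n+j}(x_N+\hbar\zeta;s)}{|v(x_N)|}.$$

The sequences $f(0,0)$ and $g(0,0)$ are nonzero.

Fix $j$ and $s$. The limiting systems in $\zeta$ have constant coefficients, so $m(t)=f_j(it,s)g_j(it,s)$ is an exponential polynomial. Lemma 2.1(c) gives $m(t)=O(1/t)$ as $t\to+\infty$. An exponential polynomial that tends to zero decays exponentially. On the other hand, Lemma 4.1 gives $|m'|\le\varepsilon|m|$ for large $t$, for every $\varepsilon>0$. Hence $m\equiv0$. Thus $f_jg_j\equiv0$ for all $j$ and $s$.

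Choose $j$ with $f_j(0,0)\ne0$. Then $g_j(0,s)=0$ for small $s$. The equation $\dot g_k=-g_{k-1}-Q_{kk}g_k$ gives $g_k(0,0)=0$ for all $k\le j$. The recurrence $gQ=x_0g$ then gives $g(0,0)=0$, a contradiction. ∎

Take $n=N$ and put $R_N(\zeta,\zeta')=R(x_N+\hbar\zeta,x_N+\hbar\zeta')$. Over distances $O(\hbar)$, the norms of $u$ and $v$ change by bounded factors. By (2.5) and Lemma 4.2,

$$(\partial_\zeta+\partial_{\zeta'})R_N=v(w)\big(D_N(w)-D_N(z)\big)u(z)\longrightarrow0$$

locally uniformly on $\mathbb C^2$. Hence, for each fixed $L$,

$$R_N(\zeta,\zeta')=R_N(\zeta+iL,\zeta'+iL)+o(1).$$

Let $\zeta,\zeta'$ lie in a fixed disc and let $L$ be large. At the shifted points, (2.4) and Lemmas 2.1(b) and 4.1 give

$$-\partial_\zeta\log R_N=\ell+O(1/L)=Y_0+O(\varepsilon+1/L).$$

Integrate from the diagonal, where $R_N=1$. Let $N\to\infty$, then $L\to\infty$, then $\varepsilon\to0$. We obtain $R_N\to e^{-(\zeta-\zeta')Y_0}$ locally uniformly on $\mathbb C^2$.

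Since $\operatorname{Im}Y_0=\pi\rho(x_0)$, formula (2.6) gives the stated limit. Cauchy's estimates cover the diagonal. The convergence is uniform in $x$ because the sequence $x_N$ was arbitrary. ∎

## 5. Proof of Theorem 3

Near $b$, write the two eigenvalues of $D_N(z)$ close to $Y(b)$ as $m_N\pm\sqrt{\Delta_N}$. The functions $m_N,\Delta_N$ are real analytic and converge. The square-root law gives $\lim\Delta_N(z)\sim c^3(z-b)$. Let $b_N$ be the simple real zero of $\Delta_N$ near $b$.

It suffices to argue along subsequences on which $D_N$ converges. The traceless part of the limiting $2\times2$ block is nonzero at $b$, since its determinant has a simple zero. So it has a cyclic vector. Using Riesz projectors we obtain real analytic matrices $T_N$, converging to an invertible limit, such that

$$T_N^{-1}(D_N-m_N)T_N=\begin{pmatrix}0&1\\ \Delta_N&0\end{pmatrix}\oplus G_N=:\hat D,\qquad G_N^{-1}=O(1).$$

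Put $\epsilon=N^{-1/3}$ and $z=b_N+\epsilon^2\zeta/c$. Write $u=e^{-N\int m_N}T_N\hat u$ and $v=e^{N\int m_N}\hat vT_N^{-1}$, with integrals starting at $b_N$. With primes denoting $\zeta$-derivatives,

$$-c\epsilon\,\hat u'=(\hat D+O(\epsilon^3))\hat u,\qquad c\epsilon\,\hat v'=\hat v(\hat D+O(\epsilon^3)). \tag{5.1}$$

Split $\hat u=(u_1,u_2,u_3)$ and $\hat v=(v_1,v_2,v_3)$, where the index $3$ refers to the block $G_N$. Set $U=(u_1,u_2/(c\epsilon))$ and $U^*=(v_1,c\epsilon v_2)$. For bounded $\zeta$,

$$U'=-\big(U_2,\ (\zeta+o(1))U_1\big)+O(\epsilon|\hat u|),\qquad (U^*)'=\big((\zeta+o(1))U^*_2,\ U^*_1\big)+O(\epsilon^2|\hat v|).$$

Divide $\hat u$ and $\hat v$ by positive constants, with product $\nu_N$, so that $|U(i)|=|U^*(i)|=1$.

**Convergence.** For a suitable region $\mathcal R$, (4.1) and Lemma 4.1 imply $|u_3|\le|u_1|+|u_2|$ and $|v_3|\le|v_1|+|v_2|$ on $\mathcal R$. Gronwall's inequality therefore bounds $U$ and $U^*$ for bounded $\zeta$ with $\operatorname{Im}\zeta\ge cL\epsilon$. Equation (5.1) carries the bounds $\hat u=O(1)$ and $\hat v=O(1/\epsilon)$ across the remaining strip of height $cL\epsilon$.

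Along a subsequence, $U\to(f,-f')$ and $U^*\to(g',g)$ locally uniformly on the closed upper half-plane. Here $f,g$ are nonzero solutions of Airy's equation.

Since $\hat u$ is real on $\mathbb R$, it is bounded on full discs. Two applications of Cauchy's estimate in (5.1) give $u_3=O(\epsilon^2)$. So $v_3u_3\to0$. Also $T_N(w)^{-1}T_N(z)=1+O(\epsilon^2)$. Therefore

$$\nu_N^{-1}e^{N\int_w^zm_N}R(z,w)\longrightarrow g'(\zeta')f(\zeta)-g(\zeta')f'(\zeta)$$

locally uniformly for $\zeta\in\mathbb C$ and $\operatorname{Im}\zeta'\ge0$.

**Identification.** The limit is not identically zero. By Lemma 2.1 and Hurwitz's theorem, it has no zeros on $\mathbb C^+\times\mathbb C^+$. So the Wronskian of $f$ and $g$ is nonzero. By (2.4), $\nu_N^{-1}$ tends to it.

On $\mathbb C^+$, Cauchy's estimate in (5.1) gives $\epsilon v_3\to0$. Thus $\hat u\to(f,0,0)$ and $c\epsilon\hat v\to(0,g,0)$ there. All $\psi_m$ and $\chi_m$ are zero-free on $\mathbb C^+$, so $f$ and $g$ are too.

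By the Airy asymptotics, $\alpha\operatorname{Ai}(\zeta)+\beta\operatorname{Ai}(e^{-2\pi i/3}\zeta)$ has zeros near the ray $\arg\zeta=\pi/3$ unless $\alpha\beta=0$. Since $f$ is real and $g$ is independent of it, we get $f\propto\operatorname{Ai}$ and $g\propto\operatorname{Bi}-i\operatorname{Ai}$.

After multiplying by $\nu_N$ the Wronskian is $1$. So we may take $f=\operatorname{Ai}$ and $g=\pi(\operatorname{Bi}-i\operatorname{Ai})$. Formula (2.6) gives the Airy kernel. ∎

## 6. Proof of Theorem 2

After §3, only the topology of $\Sigma$ remains.

Take a limit pair. For $p\in\Sigma$ outside a fixed finite set, the joint eigenvector $f(p)$ is unique up to scale. The ratios $r_j=f_{j+1}/f_j$ are real meromorphic functions on $\Sigma$. By (3.2), each has a simple pole at $\infty_x$ and a simple zero at $\infty_y$.

Let $H_x$ be the part of the first physical sheet where $\operatorname{Im}x>0$. Let $H_y$ be the part of the second where $\operatorname{Im}y<0$. By Lemma 2.1(a), $\operatorname{Im}r_j>0$ on $H_x\cup H_y$.

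**Step 1: some limit pair has $\operatorname{Im}r_j\operatorname{Im}r_{j+1}\ge0$ everywhere, for all $j$.**

Along the Toda flow, $\dot f-Q_+f$ is a multiple of $f$. Hence

$$\partial_s\arg r_j=\operatorname{Im}r_{j+1}-\operatorname{Im}r_j .$$

For almost every $p$, no $f_j(p,s)$ vanishes at any time $s$. Indeed, choose $f$ locally holomorphic in $p$ and $C^1$ in $s$. The zeros of each given multiplicity then lie on countably many $C^1$ arcs.

Put $\theta_j=|\operatorname{Arg}r_j|\in[0,\pi]$. Let $\delta_j=\min(1,|\operatorname{Im}r_{j+1}|)$ if $\operatorname{Im}r_j\operatorname{Im}r_{j+1}<0$, and $\delta_j=0$ otherwise. Checking the possible signs gives, for almost every $s$,

$$\dot\theta_j+\delta_j\le|\operatorname{Im}r_{j+1}|-|\operatorname{Im}r_j|.$$

Summing and integrating,

$$\frac1L\sum_{j=0}^{L-1}\Big(\theta_j(1)-\theta_j(0)+\int_0^1\delta_j\,ds\Big)\le\frac1L\int_0^1|\operatorname{Im}r_L|\,ds .$$

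By the Markov–Kakutani theorem, $\mathcal X$ carries a $\mathbb Z\times\mathbb R$-invariant probability measure. Choose the pair from this measure, and choose $p$ independently from a smooth positive density on $\Sigma$.

The left side is uniformly bounded and has mean $\mathbb E\delta_0$. The integral on the right is almost surely finite, and its law does not depend on $L$. So the right side tends to zero in probability. Hence $\mathbb E\delta_0=0$, which proves the claim. Fix such a pair.

**Step 2: the real locus divides $\Sigma$.**

By the open mapping theorem, the sets $\{\operatorname{Im}r_j>0\}$ all coincide. Call this set $\Sigma_+$. It contains $H_x$ and $H_y$.

On $\Gamma=r_0^{-1}(\mathbb R\cup\{\infty\})$, every $r_j$ is real or infinite. So $x=(Qf)_0/f_0$ and $y=(Pf)_0/f_0$ are real at all but finitely many points of $\Gamma$. Since $\Gamma$ has no isolated points, it equals the real locus $\Sigma(\mathbb R)$. The complement of the real locus of a real curve has at most two components. Thus $\Sigma_+$ is connected and $\Sigma$ is its double.

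**Step 3: $\Sigma_+$ is planar.**

The function $f_L/f_0$ is a combination of $f_{-d}/f_0,\dots,f_{-1}/f_0,1$ with coefficients polynomial in $x$. It therefore has $O(1)$ poles, counted with multiplicity, besides its pole of order $L$ at $\infty_x$. Hence it has $O(1)$ zeros besides its zero of order $L$ at $\infty_y$.

Taking Laplacians shows that $L^{-1}\log|f_L/f_0|$ converges in $L^1(\Sigma)$, up to additive constants. The limit is invariant under conjugation. It is harmonic except for the singularities $\log|x|$ at $\infty_x$ and $-\log|y|$ at $\infty_y$. On $\Sigma_+$ every $r_j$ has a holomorphic logarithm, so the limit is $\operatorname{Re}\Lambda$ for a single-valued holomorphic function $\Lambda$ on $\Sigma_+$.

By the conjugation symmetry, $\operatorname{Im}\Lambda$ is locally constant on $\partial\Sigma_+$, apart from jumps of size $\pi$ at the two poles. So both poles lie on the same oval.

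Consider a horizontal line that avoids the finitely many boundary values of $\operatorname{Im}\Lambda$. The number of preimages under $\Lambda$ is constant along it. Far to the right this number is at most one, because $\Lambda=\log x+\text{const}+O(1/x)$ near $\infty_x$. The open map $\Lambda$ is thus injective over a dense set, hence injective. So $\Sigma_+$ is planar, and its double is an M-curve.

**Step 4: counting ovals.**

Put $\Omega=\Sigma_+\setminus\overline{H_x\cup H_y}$. At finite points of $\partial H_x$, $\partial H_y$ and $\Sigma(\mathbb R)$ we have $\operatorname{Im}x\le0\le\operatorname{Im}y$. Neither $\Omega$ nor $H_x\cap H_y$ has a pole in its closure. The maximum principle therefore gives

$$H_x\cap H_y=\emptyset,\qquad\operatorname{Im}x<0<\operatorname{Im}y\ \text{ on }\Omega. \tag{6.1}$$

Orient the ovals as the boundary of $\Sigma_+$. Where an oval borders $\Omega$, (6.1) shows that $x$ decreases and $y$ increases along it. So no oval can border $\Omega$ at all but finitely many of its points.

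Every oval other than the one through the poles must therefore contain the lift of a bounded gap of $\mu$ or $\tilde\mu$. Hence there are at most $k+\tilde k-1$ ovals. ∎

## 7. Proof of Theorem 4

### 7.1 Geometry of the curve

**Lemma 7.1.** *Assume (H1). Then $\Sigma$ is a sphere, and $(x,y)$ is an immersion away from the poles. It is injective on the complement of the two physical sheets. At no nonreal point are both $x$ and $y$ real.*

*Proof.* By Theorem 2, $\Sigma_+$ is a disc. The part $c_x$ of $\partial H_x$ above $\operatorname{supp}\mu=[a,b]$ is a cross-cut of this disc, since $\operatorname{Im}y>0$ in its interior. Define $c_y$ in the same way.

At an end $p$ of $c_x$, the function $x-x(p)$ vanishes to twice the order of $y-y(p)$. At an end of $c_y$ the reverse holds. So the four ends are distinct. Hence $\Omega$ is a quadrilateral bounded by $c_x$, $c_y$ and two real arcs. The last assertion follows from (6.1) and (H1).

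Near $c_x$, the set $\Sigma_+\cap\{\operatorname{Im}x>0\}$ is $H_x$, on which $x$ is injective. So $dx\ne0$ in the interior of $c_x$. At its ends, $x-x(p)$ has order exactly two, so $dy\ne0$. The same reasoning applies to $c_y$.

In the interior of the two real arcs, $dx\neq0$ by (6.1), and $x$ decreases. One arc starts at $x=a$ and the other ends at $x=b$. So $x$ is injective on their union.

The signs of $\operatorname{Im}x$ and $\operatorname{Im}y$ distinguish the real arcs, $c_x$, $c_y$, $\Omega$ and their conjugates from one another. It remains to treat $\Omega$.

Suppose injectivity or immersion fails at $p\in\Omega$. By (6.1), we can choose $t\in(0,1)$ so that $F=(1-t)x+ty$ is real at $p$. Then $F$ takes every value near $F(p)$ at least twice in $\Omega$, counting multiplicity. Take such a value $\xi+i\varepsilon$, where $\xi$ is real and not the image of a corner, and $\varepsilon>0$ is small.

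Now $F$ maps the interior of $c_x$ into $\mathbb C^+$, and the rest of $\partial\Omega$ into the closed lower half-plane. So the argument of $F-\xi-i\varepsilon$ changes by less than $2\pi$ along $c_x$, and by less than $\pi$ along the rest. The winding number is at most one, a contradiction. ∎

### 7.2 Convergence of the recurrence coefficients

Let $S$ be the shift, $(Sf)_j=f_{j+1}$.

**Lemma 7.2.** *Under (H1) and (H2), the curve has a parametrization (1.1), and $\mathcal X$ consists of the single pair $(x(S),y(S))$.*

*Proof.* For a limit pair, let $f$ and $g$ be the right and left joint eigenvectors. Define the meromorphic differential

$$\varpi=\frac{f_0\,g_0}{g[\Pi,Q]f}\,dx .$$

By §2.3, $\varpi/dx$ is a fixed linear functional of the spectral projector of $D(x)$ for the eigenvalue $y$. By (2.4), $\varpi=\lim\psi_n\chi_n\,dx$ on $H_x$. So $\varpi$ is holomorphic on $H_x$ and on its conjugate. By (3.1), $\varpi\sim dx/x$ at $\infty_x$.

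Differentiating the eigenvalue equations gives $(Q-x)df=f\,dx$ and $(P-y)df=f\,dy$. Therefore

$$g[\Pi,Q]f\,dy-g[\Pi,P]f\,dx=g\,[\Pi,[Q,P]]\,df=0 .$$

It follows that $\tilde\varpi=-\varpi$. So the corresponding statements hold on the second physical sheet.

If there are no outliers, $\varpi$ is also holomorphic at the finite real points of the physical sheets. To see this, write

$$\psi_n(z)\chi_n(z)=\int\frac{K_{n+1}(t,t)-K_n(t,t)}{z-t}\,dt .$$

Let $[t_1,t_2]$ be disjoint from $\operatorname{supp}\mu$. A small neighbourhood of this interval contributes $o(1)/|\operatorname{Im}z|$. The remainder is holomorphic on the closed disc with diameter $[t_1,t_2]$, and is $O(1/|\operatorname{Im}z|)$ by Lemma 2.1(c). After multiplication by $(z-t_1)(z-t_2)$ it is uniformly bounded on the boundary circle, hence inside. So the limit is holomorphic across $(t_1,t_2)$.

Now fix a point $(x_0,y_0)$ of the affine curve. The sum of the projectors of $D(x)$ for the eigenvalues near $y_0$ is holomorphic at $x_0$. Multiply it by $F(x,D(x))$, for any polynomial $F$. We find that the residues of $F(x,y)\varpi$ at the points above $(x_0,y_0)$ sum to zero.

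By Lemma 7.1 and either alternative in (H2), $\varpi$ can have a pole at no more than one of these points. That point is immersed, so polynomials $F$ realize arbitrary jets there. Hence there is no pole.

Thus $\varpi$ has only the simple poles $\infty_x,\infty_y$, with fixed residues. On a sphere this determines $\varpi$, so it is the same for every limit pair. By (2.2),

$$\partial_s(\psi_m\chi_m)=\psi_{m+1}\chi_m-\psi_m\chi_{m-1}.$$

In the limit this reads $0=(r_j-r_{j-1})\varpi$. So all the $r_j$ equal one function $z$.

As in Step 3 of §6, $z^L=f_L/f_0$ has $O(1)$ poles other than $\infty_x$. So $z$ has none. It is therefore the unique coordinate on $\Sigma$ with $z\sim x$ at $\infty_x$ and $z(\infty_y)=0$. Substituting $f_j=z^j$ in the eigenvalue equations proves the lemma. ∎

### 7.3 The formal solution

Let $\mathbf a_n$ be the vector of band entries in row $n$ of $Q$ and $P$, omitting $Q_{n,n+1}=1$. Take a constant vector $\mathbf a=(\alpha_k,\gamma,\beta_k)$ and replace $n\hbar$ by $T$. The string equations become

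$$V'(x)-y=T/z+O(z^{-2})\ \text{ at }\infty,\qquad W'(y)-x=O(z)\ \text{ at }0. \tag{7.1}$$

There are as many equations as unknowns. They also express $T$ and the coefficients of $V',W'$ as polynomials in $\mathbf a$ and $1/\gamma$.

*The Jacobian $J$ of (7.1) in $\mathbf a$ is invertible at our curve.* Let $(\xi,\eta)=(\delta x,\delta y)$ lie in its kernel. Comparing the variation of (7.1) with its $z$-derivative shows that the Laurent polynomial $\xi y'-\eta x'$ is $O(z^{-2})$ at $\infty$ and $O(z^{-1})$ at $0$. So it vanishes. By immersion, $\xi/x'=\eta/y'$ has no pole in $\mathbb C\setminus\{0\}$. It is bounded at $\infty$ and vanishes at $0$, so it is zero.

Now substitute

$$\mathbf a_n=\sum_{j\ge0}\hbar^j\mathbf a^{(j)}(n\hbar,V,W) \tag{7.2}$$

in (2.1), and expand the shifts in $n$ by Taylor's formula. Since $J$ is invertible, there is a unique formal solution near $(1,V,W)$ whose leading term passes through (1.1). By induction, each $\mathbf a^{(j)}$ and each of its derivatives is a universal rational function of $\mathbf a^{(0)}$, regular where $\gamma\det J\ne0$.

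*The formal solution also satisfies the Toda equations.* The matrix $\mathcal E=V'(Q)-P$ is strictly lower triangular, and $\mathcal E'=W'(P)-Q$ is strictly upper triangular. So $[P,Q]=[Q,\mathcal E]=[\mathcal E',P]$ is diagonal, and by (2.1) it equals $\hbar$.

It follows that $([Q_+,Q],[Q_+,P])$ has the allowed band shape. Vary $(Q,P)$ in this direction, and vary $V'$ by $-\hbar$. Then $\mathcal E$ varies by $-[Q-Q_+,\mathcal E]$, and $\mathcal E'$ varies by $[Q_+,\mathcal E']$. Both variations vanish in the entries constrained by (2.1). Since $J$ is invertible, this direction is the $s$-derivative of the formal solution.

### 7.4 The formal solution is asymptotic

**Lemma 7.3.** *The string and Toda equations, linearized at $(x(S),y(S))$, have no nonzero common solution that is bounded on $\mathbb Z\times\mathbb R$.*

*Proof.* The Fourier transform of a bounded solution is supported where the symbol of the system fails to be injective. So it suffices to exclude nonzero plane waves

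$$(\delta Q,\delta P)=e^{i\tau s}\operatorname{diag}(\lambda^j)\,\big(\xi(S),\eta(S)\big),\qquad|\lambda|=1,\ \tau\in\mathbb R .$$

The case $(\lambda,\tau)=(1,0)$ is excluded because $J$ is invertible. In the other cases, let $\xi_0$ be the constant term of $\xi$. The Toda equations give

$$(i\tau-(\lambda-1)z)\,\xi(z)=\xi_0\big(x(z)-x(\lambda z)\big),\qquad(i\tau-(\lambda-1)z)\,\eta(z)=\xi_0\big(y(z)-y(\lambda z)\big).$$

A nonzero solution needs $\xi_0\ne0$ and $\lambda\ne1$. The coefficient of $z^{-1}$ in the second equation then forces $\tau\ne0$.

Put $z_0=i\tau/(\lambda-1)$. Then $\lambda z_0=\bar z_0\ne z_0$. The two equations show that $x$ and $y$ are both real at the nonreal point $z_0$. This contradicts Lemma 7.1. ∎

Fix $K$ and potentials $(V_N,W_N)\to(V,W)$. For the potentials $(V_N-\hbar sx,W_N)$, let $e(m,s)$ be the difference between the true $\mathbf a_m$ and the sum of the first $K$ terms of (7.2). By Lemma 7.2, $e\to0$ uniformly on the box $|m-N|,|s|\le\sqrt N$. Put

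$$M_N=\max_{\text{box}}\ |e(m,s)|\exp\big(-N^{-1/4}(|m-N|+|s|)\big).$$

Suppose $M_N/\hbar^K\to\infty$ along a subsequence. Then the maximum is attained within $O(N^{1/4}\log N)$ of the centre of the box. Translate the maximizing point to the origin, and divide $e$ by its norm there.

The resulting functions have norm $1$ at the origin and norm at most $1+o(1)$ on compact sets. They satisfy the linearized equations up to $o(1)$, because the truncated series solves the nonlinear equations up to $O(\hbar^K)$. By Arzelà–Ascoli, a subsequence converges to a nonzero bounded solution. This contradicts Lemma 7.3.

Hence $M_N=O(\hbar^K)$. So (7.2) is an asymptotic expansion of $\mathbf a_{N+j}$ for each fixed $j$. The sequence of potentials was arbitrary, so each error bound is uniform in a neighbourhood of $(V,W)$.

### 7.5 Identification of the coefficients

For band matrices $M,M'$, the trace $\operatorname{Tr}\Pi[M,M']$ involves only entries near $(n,n)$. We have

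$$(k+1)\hbar\,\mathbb E_n\operatorname{Tr}A^k=\operatorname{Tr}\Pi[P,Q^{k+1}],\qquad(k+1)\hbar\,\mathbb E_n\operatorname{Tr}B^k=\operatorname{Tr}\Pi[P^{k+1},Q].$$

For higher cumulants, insert $\exp\sum_jt_j\operatorname{Tr}A^j$ with formal variables $t_j$. Then $\partial_{t_k}\log Z=\operatorname{Tr}\Pi Q^k$, and $\partial_{t_j}Q=[(Q^j)_+,Q]$ as in (2.2).

So every cumulant is a universal polynomial in finitely many $\mathbf a_{n+j}$, after multiplying first cumulants by $\hbar$. By §7.4 it has a full asymptotic expansion. The coefficients are universal rational functions of $\mathbf a^{(0)}$, regular where $\gamma\det J\ne0$.

We identify these rational functions near the Gaussian point $(V_0,W_0)$. At that point, (2.1) is an invertible linear system for each $\mathbf a_n$ separately, and it gives $\gamma=T/15$. Thus $(T,V',W')$ are local coordinates there on the affine space of vectors $\mathbf a$.

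Moreover, (2.1) has a unique solution as a power series in the coefficients of $V-V_0$ and $W-W_0$. Its coefficients are polynomials in $T$ and $\hbar$. By uniqueness, this solution is the Taylor expansion of (7.2). It also gives the recurrence coefficients of the formal matrix model, which obeys the same algebraic identities.

The Taylor series of our rational functions are therefore the coefficients in the $\hbar$-expansion of the formal model. For that model, expanded about one Gaussian saddle, only the powers $\hbar^{2g-2+m}$ occur. Their coefficients are those in (1.2) whenever the branch points are simple ([CEO, §4]; see also [E, Chapter 8]).

The residues in (1.2) are also rational functions of $\mathbf a$. The two families of rational functions thus agree identically. ∎

## 8. Proof of Theorem 5

Convexity means that $V''\ge\alpha$ and $W''\ge1/\alpha$ on $\mathbb R$, for some $\alpha>0$. Put $\Phi=y-\alpha x$.

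**Real points.** Let $p\in\overline{\Sigma_+}$ be a point where $x$ and $y$ are finite and real. We claim that $\operatorname{Im}\Phi\ge0$ on $\Sigma_+$ near $p$.

- On $\Omega$ this follows from (6.1).
- On $H_x$ we have $\operatorname{Im}Y(t+i\eta)\ge\alpha\eta-C\eta^3+c\eta>\alpha\eta$ for bounded $t$ and small $\eta>0$.
- On $H_y$ we have $\operatorname{Im}X(t-i\eta)<-\eta/\alpha$ in the same way.

These three sets are dense in $\Sigma_+$, which proves the claim.

By the open mapping theorem, $p$ lies on the real locus. Also $\Phi$ is a local coordinate at $p$ and increases along the oval. So every oval contains a pole. By §6 there is only one oval, and $\Sigma_+$ is a disc.

**One cut.** Suppose $\rho(t)=0$. The point of $\partial H_x$ above $t$ is then real. The lift of the half-line $t+i\mathbb R_+$ is therefore a cross-cut of $\Sigma_+$.

One side of this cross-cut does not meet $H_y$. A component of $\Omega$ on that side would have $\operatorname{Im}x=0$ on its whole boundary, which contradicts (6.1). So $\operatorname{Im}x\geq0$ throughout that side, and by the open mapping theorem $\partial H_x$ is real there. This means that $\rho$ vanishes on one of the two half-lines ending at $t$. Hence $\{\rho>0\}$ is an interval $(a,b)$.

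**Square-root edges.** Let $p$ be the point of $\partial H_x$ above $a$ or $b$. Then $dx(p)=0$, since otherwise $Y$ would be real analytic across the edge. As $d\Phi(p)\ne0$, we get $dy(p)\ne0$.

If $p$ lay in $\overline{H_y}$, then $H_y$ would fill a half-neighbourhood of $p$ and would meet $H_x$. So near $p$ we have $\Sigma_+\cap\{\operatorname{Im}x>0\}=H_x$. This is a single sector, adjacent to the real locus. Hence $x-x(p)$ has order exactly two, which gives the square-root law. The same arguments apply to $\tilde\rho$. This proves (H1).

**No real singular points.** The two poles cut the oval into two arcs, and $\Phi$ is injective on each. The function $x$ increases along the real boundary of $H_x$ and decreases along the rest of the oval. So $x\le a$ on one arc and $x\ge b$ on the other. Each real point of the affine curve therefore has exactly one branch, and that branch is immersed. This proves (H2).

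**Free energy.** Let $(V_t,W_t)=(1-t)(V_0,W_0)+t(V,W)$. The action is convex for all $t\in[0,1]$. By §7.4, the expansions hold uniformly near each $t>0$.

They also hold uniformly near $t=0$. Indeed, Lemma 2.2 is uniform on $[0,1]$. If $t_N\to0$, every limit of the recurrence coefficients solves the Gaussian string equations. These are linear and have a unique solution. The argument of §7.4 then applies with $s=0$ fixed, using this uniqueness in place of Lemmas 7.2 and 7.3.

By compactness, the expansion of

$$\partial_t\log Z_N=-N\,\mathbb E\operatorname{Tr}\big((V-V_0)(A)+(W-W_0)(B)\big)$$

is uniform on $[0,1]$. By §7.5, its coefficients are analytic in $t$ and continue the series $\partial_tF_g$ of the formal model. Integration over $[0,1]$ completes the proof. ∎
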